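\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title[The radial projection and convex energies]{On the Dirichlet problem for $p$-harmonic maps into spheres: the minimality of $x/|x|$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $x/|x|$ minimizes the $p$-energy among maps from the unit ball of $\rr^n$ to $\sss^{n-1}$ with the same boundary values, for every $n\geq2$ and every real $1\leq p<n$. For $p>1$ it is the only minimizer, and the only stationary solution which is regular near the boundary. This settles the exponents left open when Bourgoin disproved the weighted inequality behind an earlier proof. We then show that, for every $n\geq3$, the same map minimizes $\int G(|du|^2)$ for every convex non-decreasing function $G$. The first result is obtained by growing balls in slices of the domain. The second uses a topological choice of the centre in high dimensions, and a twisted periodic variational problem in low dimensions.
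\end{abstract}

\maketitle
\tableofcontents

\part{The $p$-energy}

\section*{Introduction}

Let $\Omega\subset\rr^n$ be a bounded open set, $n\geq 2$. We denote by $W^{1,p}(\Omega,\sss^{n-1})$ the set of $u\in W^{1,p}(\Omega,\rr^n)$ with $|u|=1$ almost everywhere. The $p$-energy of such a map is
\[
E_p(u)=\int_\Omega|du|^p,
\]
where $|du|$ is the Hilbert-Schmidt norm of the differential. For $p>1$, the critical points of $E_p$ under variations in the target are the weakly $p$-harmonic maps. They solve
\begin{equation}\label{eq_pharm}
\dive(|du|^{p-2}du)+|du|^pu=0.
\end{equation}
A weakly $p$-harmonic map is called stationary if it is also critical under variations in the domain, that is,
\begin{equation}\label{eq_stat}
\int_\Omega|du|^{p-2}\Big(|du|^2\dive X-p\sum_{i,j}\langle\partial_iu,\partial_ju\rangle\,\partial_iX^j\Big)=0
\end{equation}
for all $X\in C^\infty_c(\Omega,\rr^n)$.

For compact targets of non-positive curvature, Pigola and Veronelli \cite{PV} showed that the Dirichlet problem for $p$-harmonic maps, $p\geq2$, has a regular minimizing solution in each relative homotopy class, and they studied its uniqueness. Regularity comes from the theory of Hardt and Lin \cite{HL}, because such targets admit no non-constant $p$-minimizing tangent map. Uniqueness comes from the convexity of the distance. Neither tool is available for a spherical target, and there even the simplest Dirichlet problem, whose datum is the identity of the boundary sphere, has resisted a complete solution. The natural candidate is the radial projection
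\[
u_0(x)=\frac{x}{|x|},\qquad |du_0|^2=\frac{n-1}{|x|^2},
\]
which has locally finite $p$-energy exactly when $p<n$. For $1\leq p<n$ we set
\[
\cA_p(\Omega)=\{u\in W^{1,p}(\Omega,\sss^{n-1}):u-u_0\in W^{1,p}_0(\Omega,\rr^n)\}.
\]

\begin{prb}\label{problem}
Let $B$ be the unit ball of $\rr^n$ and let $1\leq p<n$. Does $u_0$ minimize $E_p$ in $\cA_p(B)$? In other words, is $u_0$ a $p$-minimizing tangent map?
\end{prb}

For $p=2$ the answer is positive by the work of J\"ager and Kaul \cite{JK} when $n\geq7$, of Brezis, Coron and Lieb \cite{BCL} when $n=3$, and of Lin \cite{Li} for all $n\geq3$. Integer exponents were settled by Coron and Gulliver \cite{CG}; see also Avellaneda and Lin \cite{AL}. Hardt, Lin and Wang \cite{HLW} treated the interval $n-1<p<n$. When $n\geq7$, Hardy's inequality covers $2\leq p\leq n-2\sqrt{n-1}$; see Wang \cite{Wa} and Hong \cite{Ho1}.

A positive answer for all $1<p\leq n-1$ was stated by Hong in \cite{Ho2}. The argument passes through the minimality of $u_0$ for the weighted energy $\int|x|^{2-p}|du|^2$. Bourgoin \cite{Bo} later proved that this weighted minimality is false in general, and pointed out that Problem \ref{problem} was therefore still open for non-integer $p$ between $n-2\sqrt{n-1}$ and $n-1$. The obstruction can be checked in a few lines; see Remark \ref{rem_weight}. Our first result solves the problem for all exponents.

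\begin{thm}\label{th_p}
Let $n\geq2$, $1\leq p<n$, and let $\Omega\subset\rr^n$ be a bounded open set. Then
\[
\int_\Omega|du|^p\geq\int_\Omega|du_0|^p\qquad\text{for every }u\in\cA_p(\Omega).
\]
If $p>1$, equality holds only for $u=u_0$.
\end{thm}

The proof of the inequality uses none of the cases listed above, but it borrows two ideas. From Coron and Gulliver we take the averaging over projections onto lower dimensional spheres, which we apply to a fractional power of the Jacobian. From Sandier \cite{Sa} and Jerrard \cite{Je} we take the method of growing and merging balls, devised for Ginzburg-Landau vortices. In our setting this method loses nothing, and it lets the centre of the comparison depend on the competitor.

As a consequence, uniqueness holds well beyond the class of minimizers.

\begin{thm}\label{th_unique}
Let $1<p<n$. Suppose that $u\in\cA_p(B)$ is a stationary $p$-harmonic map which is $C^1$ in a neighborhood of $\partial B$ in $\overline B$. Then $u=u_0$.
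\end{thm}

Weak solutions of \eqref{eq_pharm} with this datum are not unique, already for $n=3$ and $p=2$; see Poon \cite{Po}.

In Part 2 we prove that the minimality of $u_0$ does not depend on the integrand being a power. For $n\geq3$ it holds for every convex non-decreasing function of $|du|^2$; see Theorem \ref{th_convex}.

Throughout the paper $B_r(x)$ is an open Euclidean ball, $B_r=B_r(0)$, and $\omega_k$ is the volume of $\sss^k$. Maps in $\cA_p(\Omega)$ are extended by $u_0$ outside $\Omega$, so they belong to $W^{1,p}_{loc}(\rr^n,\sss^{n-1})$.

\section{Minimality of the radial projection}

The next three subsections contain an approximation lemma, a sharp estimate for maps from $\rr^{k+1}$ to $\sss^k$, and an averaging inequality. They are combined in Subsection \ref{sub_proof}.

\subsection{Retractions and approximation}

The material of this subsection is standard, see \cite{HL,HKL,BZ}. We include it in the form that we need.

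Let $D$ be the closed unit ball of $\rr^m$, $m\geq2$. For $|b|\leq1/4$, let $\Pi_b:D\setminus\{b\}\to\sss^{m-1}$ send $\xi$ to the point where the ray from $b$ through $\xi$ meets the sphere. Then $\Pi_b$ is the identity on $\sss^{m-1}$, and $\Pi_b(\xi)$ is a smooth function of $b$ and of $(\xi-b)/|\xi-b|$. In particular $|d\Pi_b(\xi)|\leq C/|\xi-b|$.

\begin{lemma}\label{lem_retr}
Let $U$ be a bounded open subset of a Euclidean space, let $1\leq p<m$ and let $w\in W^{1,p}(U,\rr^m)$.
\begin{enumerate}
\item[(a)] If $w\neq0$ a.e. and $|dw|/|w|\in L^p(U)$, then $w/|w|\in W^{1,p}$, and its differential is given by the chain rule.
\item[(b)] If $|w|\leq1$ and $A\subset U$ is measurable, then for all $b$ in a subset of $\{|b|<1/4\}$ of positive measure we have $\Pi_b\circ w\in W^{1,p}(U,\sss^{m-1})$ and
\[
\int_A|d(\Pi_b\circ w)|^p\leq C(m,p)\int_A|dw|^p.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
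The differentials of the maps $w/(|w|^2+\delta)^{1/2}$ are bounded by $|dw|/|w|$. So (a) follows by dominated convergence as $\delta\to0$. Since $p<m$, Fubini's theorem gives
\[
\int_{|b|<1/4}\int_A\frac{|dw|^p}{|w-b|^p}\,dx\,db\leq C\int_A|dw|^p,
\]
and the same holds with $U$ in place of $A$. Also, for almost every $b$ we have $w\neq b$ a.e. Now (b) follows from (a), applied to $w-b$, and from Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{lem_approx}
Let $k\geq1$, $1\leq p<k+1$ and $0<\rho<\rho'$. Let $v\in W^{1,p}_{loc}(\rr^{k+1},\sss^k)$ be equal to $y/|y|$ outside $B_\rho$. Then there are maps $v_j\in W^{1,p}_{loc}(\rr^{k+1},\sss^k)$, smooth outside a finite subset of $B_{\rho'}$ and equal to $y/|y|$ outside $B_{\rho'}$, such that $dv_j\to dv$ in $L^p(B_{\rho'})$.
\end{lemma}

\begin{proof}
Mollify $v$, and interpolate with $v$ by a cut-off function in the annulus $\rho<|y|<\rho'$. This gives smooth maps $w_j:\rr^{k+1}\to\rr^{k+1}$ with $|w_j|\leq1$ and $w_j=v$ outside $B_{\rho'}$, which converge to $v$ in $W^{1,p}(B_{\rho'})$ and a.e. The measure of $A_j=\{|w_j|<1/2\}$ tends to zero. By Lemma \ref{lem_retr} and Sard's theorem, $w_j$ has a regular value $b_j$, $|b_j|<1/4$, such that $v_j=\Pi_{b_j}\circ w_j$ satisfies
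\[
\int_{A_j}|dv_j|^p\leq C\int_{A_j}|dw_j|^p\to0.
\]
The map $v_j$ is smooth outside the finite set $w_j^{-1}(b_j)$. Since $\Pi_{b_j}\circ v=v$, outside $A_j$ we have
\[
dv_j-dv=d\Pi_{b_j}(w_j)(dw_j-dv)+\big(d\Pi_{b_j}(w_j)-d\Pi_{b_j}(v)\big)dv.
\]
Both terms tend to zero in $L^p$, because $d\Pi_b(\xi)$ is bounded and uniformly continuous for $|b|\leq1/4$ and $1/2\leq|\xi|\leq1$.
\end{proof}

\subsection{A sharp estimate for powers of the Jacobian}

For a linear map $A$ between Euclidean spaces, let $J_k(A)$ be the Hilbert-Schmidt norm of $\Lambda^kA$. When $A$ has rank at most $k$, this is the product of its $k$ largest singular values. Restricting $A$ to a subspace does not increase $J_k$.

\begin{proposition}\label{prop_balls}
Let $k\geq1$ be an integer and let $k\leq p<k+1$. If $v\in W^{1,p}_{loc}(\rr^{k+1},\sss^k)$ equals $y/|y|$ outside $B_\rho$, then
\[
\int_{B_\rho}J_k(dv)^{p/k}\geq\int_{B_\rho}|y|^{-p}dy.
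\]
\end{proposition}

\begin{proof}
The function $J_k^{p/k}$ is continuous and homogeneous of degree $p$. So we may apply Lemma \ref{lem_approx}, and let $j\to\infty$ and $\rho'\to\rho$ at the end. Thus we assume that $v$ is smooth outside a finite set $S\subset B_\rho$. The local degrees of $v$ at the points of $S$ add up to $1$. Put $f=J_k(dv)^{p/k}$ and
\[
\Phi(r)=\int_{B_r}|y|^{-p}dy=\frac{\omega_k}{k+1-p}\,r^{k+1-p}.
\]
Since $0<k+1-p\leq1$, the function $\Phi$ is subadditive.

Suppose that a sphere $\partial B_r(c)$ avoids $S$ and that $v$ has non-zero degree on it. The area formula gives $\int_{\partial B_r(c)}J_k(dv)\geq\omega_k$, and H\"older's inequality yields
\begin{equation}\label{eq_sphere}
\int_{\partial B_r(c)}f\geq\omega_kr^{k-p}=\Phi'(r).
\end{equation}

Call a closed ball of radius $r\geq0$ \emph{good} if the integral of $f$ over it is at least $\Phi(r)$. Its degree is the sum of the local degrees at the points of $S$ which it contains. Consider a finite family of pairwise disjoint good balls covering $S$. The points of $S$ form such a family. If the family has more than one member, we construct a smaller one as follows.

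At least one ball has non-zero degree. Enlarge it concentrically until it first touches another member. By \eqref{eq_sphere} it remains good. We now have good balls with disjoint interiors, two of which meet. Replace two balls which meet by one closed ball which contains both and whose radius is the sum of their radii. Repeat this until the balls are pairwise disjoint. Each resulting ball contains the good balls from which it was formed. These have disjoint interiors, and their radii add up to its radius. By subadditivity, it is good.

After finitely many steps we have a single good ball containing $S$, with some centre $c$. Its degree is $1$, so by \eqref{eq_sphere} all larger concentric balls are good. Choose one of them, of radius $R$, which contains $B_\rho$. Since $f=|y|^{-p}$ outside $B_\rho$,
\[
\Phi(R)\leq\int_{B_R(c)}f=\int_{B_\rho}f-\Phi(\rho)+\int_{B_R(c)}|y|^{-p}dy.
\]
The last integral is at most $\Phi(R)$, because $|y|^{-p}$ is radially decreasing. Hence $\int_{B_\rho}f\geq\Phi(\rho)$.
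\end{proof}

\subsection{Averaging over projections}

Let $1\leq k\leq n-1$ and $k\leq p<k+1$. Let $\cG$ be the Grassmannian of $(k+1)$-dimensional subspaces of $\rr^n$, with its invariant probability measure $dP$. We write $\pi_P$ for the orthogonal projection onto a subspace $P$, and we set
\[
\sigma_P(\xi)=\frac{\pi_P\xi}{|\pi_P\xi|},\qquad
\kappa=\int_\cG|\pi_P\xi|^{-p}dP\qquad(\xi\in\sss^{n-1}).
\]
The constant $\kappa$ does not depend on $\xi$. It is finite because $p<k+1$.

\begin{lemma}\label{lem_avg}
For every $\xi\in\sss^{n-1}$ and every linear map $A:\rr^n\to\xi^\perp$,
\[
\int_\cG J_k\big(d\sigma_P(\xi)A\big)^{p/k}dP\leq\kappa\Big(\frac{|A|^2}{n-1}\Big)^{p/2}.
\]
\end{lemma}

\begin{proof}
If $\pi_P\xi\neq0$, the space $V=P\cap\xi^\perp=P\cap(\pi_P\xi)^\perp$ has dimension $k$, and $d\sigma_P(\xi)=|\pi_P\xi|^{-1}\pi_V$. The orthogonal maps fixing $\xi$ preserve $dP$ and $|\pi_P\xi|$, and they act transitively on the $k$-planes of $\xi^\perp$. Therefore the left hand side equals
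\[
\kappa\int J_k(\pi_VA)^{p/k}dV,
\]
where $dV$ is the invariant probability measure on these $k$-planes.

Let $\mu_1,\dots,\mu_{n-1}\geq0$ be the eigenvalues of $AA^*$ on $\xi^\perp$. Let $V_I$, $|I|=k$, be the coordinates of a unit $k$-vector spanning $V$ in an orthonormal basis of eigenvectors. Then $J_k(\pi_VA)^2=\sum_IV_I^2\prod_{i\in I}\mu_i$. By symmetry all the $V_I^2$ have the same mean. Maclaurin's inequality gives
\[
\int J_k(\pi_VA)^2dV=\binom{n-1}{k}^{-1}\sum_{|I|=k}\prod_{i\in I}\mu_i\leq\Big(\frac{|A|^2}{n-1}\Big)^k.
\]
Since $p/k<2$, the lemma follows from Jensen's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th_p}}\label{sub_proof}

Let $k$ be the integer part of $p$, so that $1\leq k\leq n-1$. Fix $u\in\cA_p(\Omega)$. After extending $u$, we may replace $\Omega$ by any ball $B_R\supset\Omega$. There are three steps.

\medskip
\textbf{Step 1. Slicing.} By Fubini's theorem, on every ball $B_{R'}$,
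\[
\int_\cG\int_{B_{R'}}\frac{1+|du|^p}{|\pi_Pu|^p}\,dx\,dP=\kappa\int_{B_{R'}}(1+|du|^p)<\infty.
\]
By Lemma \ref{lem_retr}(a), for almost every $P$ the map $u_P=\sigma_P\circ u$ belongs to $W^{1,p}_{loc}$. It takes values in the unit sphere of $P$. Fix such a $P$, and write $x=y+z$ with $y\in P$ and $z\in P^\perp$. For almost every $z$ with $|z|<R$, the map $y\mapsto u_P(y+z)$ is in $W^{1,p}_{loc}$, and it equals $y/|y|$ when $|y|^2>R^2-|z|^2$. Its differential is the restriction of $du_P$ to $P$. We apply Proposition \ref{prop_balls} and integrate in $z$ (there is a single slice if $k=n-1$). This gives
\begin{equation}\label{eq_slice}
\int_{B_R}J_k(du_P)^{p/k}\geq\int_{B_R}|\pi_Px|^{-p}dx.
\end{equation}

\medskip
\textbf{Step 2. The energy inequality.} Integrate \eqref{eq_slice} over $\cG$, and use Lemma \ref{lem_avg} with $\xi=u(x)$ and $A=du(x)$. We obtain
\[
\frac{\kappa}{(n-1)^{p/2}}\int_{B_R}|du|^p\geq\kappa\int_{B_R}|x|^{-p}dx,
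\]
which is the required inequality.

\medskip
\textbf{Step 3. The equality case.} Let $p>1$ and suppose that equality holds. By Step 2, $u$ minimizes the $p$-energy for its boundary values on every large ball. By the partial regularity theorem of Hardt and Lin \cite{HL}, $u$ is locally $C^{1,\alpha}$ outside a closed set $S$ of Hausdorff dimension at most $n-2$. In particular $U=\rr^n\setminus(S\cup\{0\})$ is connected.

Let $U'$ be the interior of $\{x\in U:u(x)=u_0(x)\}$. It is not empty. If $x\in U$ is a limit of points of $U'$, then $du(x)=du_0(x)\neq0$. Near $x$, the system \eqref{eq_pharm} is therefore strongly elliptic and depends analytically on $u$ and $du$. So $u$ is smooth near $x$ by Schauder theory, and real analytic by Morrey's theorem \cite{Mo}. Since $u_0$ is analytic as well, $x\in U'$. Thus $U'=U$, and $u=u_0$ a.e. \qed

\begin{remark}\label{rem_weight}
Here is why a weight centred at the origin cannot replace the argument above; compare \cite{Bo}. Write $x=r\vartheta$ with $|\vartheta|=1$. Fix a unit vector $e$ and $g\in C_c^\infty(0,1)$, and let $w=g(r)(e-\langle e,\vartheta\rangle\vartheta)$. Along the variation $(u_0+sw)/|u_0+sw|$, the coefficient of $s^2$ in $\int_B|x|^{2-p}|du|^2$ is
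\[
\int_Br^{2-p}\big(|dw|^2-|du_0|^2|w|^2\big)
=\frac{n-1}{n}\,\omega_{n-1}\int_0^1\Big(g'^2-\frac{n-3}{r^2}g^2\Big)r^{n+1-p}dr.
\]
The best constant in the corresponding Hardy inequality is $(n-p)^2/4$. Hence, for $n\geq4$ and $n-2\sqrt{n-3}<p<n$, the map $u_0$ is unstable for the weighted energy, although it minimizes $E_p$.
\end{remark}

\section{Uniqueness among stationary maps}

The classical Pohozaev argument bounds the energy of a stationary map from above by the energy of the cone over its boundary values. Theorem \ref{th_p} supplies the opposite bound.

\begin{proof}[Proof (of Theorem \ref{th_unique})]
In \eqref{eq_stat} take $X=\chi(|x|)x$, and let $\chi$ increase to the characteristic function of $[0,1)$. Since $u$ is $C^1$ near $\partial B$, we get
\[
(n-p)\int_B|du|^p=\int_{\partial B}|du|^{p-2}\big(|du|^2-p|\partial_ru|^2\big).
\]
On $\partial B$ the map $u$ is the identity. So the last integrand is $g(|\partial_ru|^2)$, where
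\[
g(s)=(n-1+s)^{\frac p2-1}\big(n-1-(p-1)s\big).
\]
For $s\geq0$ we have
\[
g'(s)=-\frac p2\,(n-1+s)^{\frac p2-2}\big(n-1+(p-1)s\big)<0.
\]
It follows that
\[
\int_B|du|^p\leq\frac{(n-1)^{p/2}\,\omega_{n-1}}{n-p}=\int_B|du_0|^p.
\]
By the equality case of Theorem \ref{th_p}, $u=u_0$.
\end{proof}

\part{Convex energies}

\section*{Introduction}

From now on $n\geq3$. Since a single map minimizes all the $p$-energies, one may ask whether there is a reason which does not involve the exponent. We show that the energy density of any competitor is more concentrated than that of $u_0$, in the following sense.

\begin{thm}\label{th_convex}
Let $n\geq3$, let $\Omega\subset\rr^n$ be a bounded open set, and let $G:[0,\infty)\to\rr$ be convex and non-decreasing. Then
\[
\int_\Omega G(|du|^2)\geq\int_\Omega G(|du_0|^2)\qquad\text{for every }u\in\cA_2(\Omega).
\]
If $G$ is strictly increasing and the right hand side is finite, equality holds only for $u=u_0$.
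\end{thm}

The choice $G(s)=s^{p/2}$ gives a second, independent proof of the inequality in Theorem \ref{th_p} for $p\geq2$. The theorem also covers all Orlicz energies which are convex in $|du|^2$, and degenerate ones such as $\int(|du|^2-t)_+$. The latter is not a positive combination of $p$-energies, so its minimality is not a formal consequence of Part 1. To our knowledge, Theorem \ref{th_convex} has not been stated before.

The averaging of Part 1 uses the homogeneity of the integrand, so a different proof is needed. For $n\geq7$ we use Hardy's inequality, as J\"ager and Kaul did \cite{JK}. The new point is that the centre is chosen by a degree argument, separately at each scale. This way of choosing a centre goes back to Weinberger \cite{We} and Hersch \cite{He}.

For $3\leq n\leq6$ the Hardy constant is too small. We then move the problem to a closed manifold by periodization. A reduction of this kind is made on the target in \cite{PV}. Ours is made on the domain, and it is twisted so that the topological obstruction survives. In these dimensions we use the regularity theorems of Schoen and Uhlenbeck \cite{SU1,SU2} and of Okayasu \cite{Ok}.

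We do not know whether Theorem \ref{th_convex} extends to all convex non-decreasing functions of $|du|$ itself. Theorem \ref{th_p} covers the powers.

\section{Scheme of the proof}\label{sec_scheme}

Every convex non-decreasing function is, up to a constant, a superposition of the functions $(s-t)_+$. So we fix $t>0$ and set
\[
I_t(u)=\int_{\rr^n}(|du|^2-t)_+,\qquad
r_t=\Big(\frac{n-1}{t}\Big)^{1/2},\qquad
\Theta_0=\frac{n-1}{n-2}\,\omega_{n-1}.
\]
We have $\int_{B_r}|du_0|^2=\Theta_0r^{n-2}$, and $|du_0|^2>t$ exactly on $B_{r_t}$. Therefore
\begin{equation}\label{eq_It0}
I_t(u_0)=\Theta_0r_t^{n-2}-t|B_{r_t}|.
\end{equation}
Theorem \ref{th_convex} will be deduced from the next statement.

\begin{theorem}\label{th_It}
Let $u\in W^{1,2}_{loc}(\rr^n,\sss^{n-1})$ be equal to $u_0$ outside a compact set. Then $I_t(u)\geq I_t(u_0)$ for every $t>0$.
\end{theorem}

By \eqref{eq_It0}, it would be enough to find a ball of radius $r_t$ on which the Dirichlet energy of $u$ is at least $\Theta_0r_t^{n-2}$. For $n\geq7$ such a ball is found in Section \ref{sec_high}.

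For $n\leq6$ we first replace $u$ by a minimizer of a periodic problem. In Section \ref{sec_periodic} we show that this minimizer satisfies a monotonicity formula and has a tangent map of non-zero degree. By Section \ref{sec_degree}, the density at that point is at least $\Theta_0$. Monotonicity then carries this bound up to the radius $r_t$.

\section{Balanced spheres in high dimensions}\label{sec_high}

\begin{proposition}\label{prop_high}
Let $n\geq7$ and let $u$ be as in Theorem \ref{th_It}. For every $r>0$ there is $a\in\rr^n$ such that
\[
\int_{B_r(a)}|du|^2\geq\Theta_0r^{n-2}.
\]
\end{proposition}

\begin{proof}
Let $m(a)\in\rr^n$ be the mean value of the trace of $u$ on $\partial B_r(a)$. The map $m$ is continuous, because translations are continuous in $W^{1,2}_{loc}$. For large $|a|$ we have $u=u_0$ near $\partial B_r(a)$, and so $\langle m(a),a\rangle>0$. By Brouwer's theorem, $m(a)=0$ for some $a$.

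Let $\bar u$ be the average of $u$ over the orthogonal group centred at $a$, and let $\tilde u=u-\bar u$. Then $\bar u\in W^{1,2}_0(B_r(a),\rr^n)$, and $\tilde u$ has mean zero on the spheres centred at $a$. The maps $\bar u$ and $\tilde u$ are orthogonal both for the Dirichlet integral on $B_r(a)$ and in $L^2(B_r(a),|x-a|^{-2}dx)$. Apply Hardy's inequality to $\bar u$, and the Poincar\'e inequality on each sphere to $\tilde u$. This gives
\[
\int_{B_r(a)}|du|^2\geq\frac{(n-2)^2}{4}\int_{B_r(a)}\frac{|\bar u|^2}{|x-a|^2}+(n-1)\int_{B_r(a)}\frac{|\tilde u|^2}{|x-a|^2}.
\]
For $n\geq7$ we have $(n-2)^2/4\geq n-1$. As $|u|=1$, the right hand side is at least $(n-1)\int_{B_r(a)}|x-a|^{-2}=\Theta_0r^{n-2}$.
\end{proof}

\section{Harmonic self-maps of non-zero degree}\label{sec_degree}

The following lower bound is essentially due to Ramanathan \cite{Ra}. We give the short proof.

\begin{lemma}\label{lem_degree}
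Let $\ell\geq2$ and let $\varphi:\sss^\ell\to\sss^\ell$ be a smooth harmonic map of non-zero degree. Then $\int_{\sss^\ell}|d\varphi|^2\geq\ell\,\omega_\ell$.
\end{lemma}

\begin{proof}
For $|a|<1$ consider the conformal diffeomorphism of $\sss^\ell$
\[
\gamma_a(x)=a+(1-|a|^2)\frac{x+a}{|x+a|^2}.
\]
The mean value of $\varphi\circ\gamma_a$ extends continuously to the closed ball $|a|\leq1$, with boundary values $\varphi(a)$. Since $\deg\varphi\neq0$, it vanishes at some interior point $a$. For this $a$, the Poincar\'e inequality and a change of variables give
\[
\ell\,\omega_\ell\leq\int_{\sss^\ell}|d(\varphi\circ\gamma_a)|^2=\int_{\sss^\ell}|d\varphi|^2\lambda^{\ell-2},
\]
where $\lambda$ is the conformal factor of $\gamma_a^{-1}$. In suitable coordinates, $\lambda$ is one of the functions
\[
\lambda_\tau=(\cosh\tau+x_1\sinh\tau)^{-1},\qquad\tau\geq0.
\]
Since $\lambda_0=1$, it remains to show that $\int|d\varphi|^2\lambda_\tau^{\ell-2}$ is non-increasing in $\tau$.

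A smooth harmonic map is stationary. The vector field $X=f(x_1)\nabla x_1$ satisfies $\nabla X=f'\,dx_1\otimes\nabla x_1-x_1f\,\mathrm{Id}$, so stationarity reads
\[
\int_{\sss^\ell}\big((1-x_1^2)f'-(\ell-2)x_1f\big)|d\varphi|^2=2\int_{\sss^\ell}f'\,|d\varphi(\nabla x_1)|^2.
\]
Take $f=-\lambda_\tau^{\ell-2}$. Then $f'=(\ell-2)\lambda_\tau^{\ell-1}\sinh\tau\geq0$, and
\[
(1-x_1^2)f'-(\ell-2)x_1f=(\ell-2)\lambda_\tau^{\ell-1}(\sinh\tau+x_1\cosh\tau)=-\partial_\tau\lambda_\tau^{\ell-2}.
\]
This proves the monotonicity, and the lemma.
\end{proof}

\section{A twisted periodic problem in low dimensions}\label{sec_periodic}

In this section $3\leq n\leq6$, the number $t>0$ is fixed, and $u$ is as in Theorem \ref{th_It}.

\subsection{Periodization}

Let $e_1,\dots,e_n$ be the standard basis of $\rr^n$, and let $R_i$ be the reflection which changes the sign of the $i$-th coordinate. Given $L>0$, we call a map $w:\rr^n\to\rr^n$ \emph{twisted} if
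\[
w(x+Le_i)=R_iw(x),\qquad i=1,\dots,n.
\]
Twisted maps are the sections of a flat vector bundle of rank $n$ over the torus $\rr^n/L\zz^n$. If $w$ is twisted, then $|dw|$ is periodic. We write $Q=[-L/2,L/2]^n$.

\begin{lemma}\label{lem_twist}
\begin{enumerate}
\item[(a)] Every continuous twisted map has a zero.
\item[(b)] For all large $L$ there is a twisted map $w\in W^{1,2}_{loc}(\rr^n,\sss^{n-1})$ with $\int_Q(|dw|^2-t)_+\leq I_t(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $h:\rr\to\rr$ which vanishes only on $\zz$ and satisfies $h(s+1)=-h(s)$ for all $s$, and $h(s)=s$ for $|s|\leq1/4$. The map
\[
H(x)=\big(h(x_1/L),\dots,h(x_n/L)\big)
\]
is twisted. As a section over the torus it has exactly one zero, which is non-degenerate. So the mod $2$ Euler number of the bundle is $1$, and (a) follows.

The map $H/|H|$ equals $u_0$ on $Q'=[-L/4,L/4]^n$. On $Q\setminus Q'$ its differential is bounded by $C/L$. Take $L$ so large that $C^2/L^2\leq t$ and that $u=u_0$ outside a compact subset of the interior of $Q'$. Set $w=u$ on $Q'$ and $w=H/|H|$ on $Q\setminus Q'$. The twisted extension of $w$ satisfies (b).
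\end{proof}

Fix such an $L$ with $L>2r_t$. The integrand $(|A|^2-t)_+$ is convex in $A$ and bounded below by $|A|^2-t$. By the direct method, there is a map $v$ which minimizes $\int_Q(|dv|^2-t)_+$ among twisted maps in $W^{1,2}_{loc}(\rr^n,\sss^{n-1})$. Put
\[
e=\max\{|dv|^2,t\}.
\]
By Lemma \ref{lem_twist}(b),
\begin{equation}\label{eq_compare}
\int_Q(e-t)\leq I_t(u).
\end{equation}
A ball of radius $r<L/2$ embeds in the torus. Hence, for any sphere valued $W^{1,2}$ map $w$ on $B_r(x)$ with the same trace as $v$,
\begin{equation}\label{eq_locmin}
\int_{B_r(x)}e\leq\int_{B_r(x)}\max\{|dw|^2,t\}.
\end{equation}

\subsection{Monotonicity and tangent maps}

For $0<r<L/2$ define
\[
\theta(x,r)=r^{2-n}\int_{B_r(x)}e.
\]
This is a continuous function of $(x,r)$.

\begin{lemma}\label{lem_mono}
The function $r\mapsto\theta(x,r)$ is non-decreasing.
\end{lemma}

\begin{proof}
For almost every $r$, the map $w(x+s\vartheta)=v(x+r\vartheta)$, where $|\vartheta|=1$ and $0<s<r$, is admissible in \eqref{eq_locmin}. Since $r/s\geq1$, it satisfies
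\[
\max\{|dw|^2(x+s\vartheta),t\}\leq\frac{r^2}{s^2}\,e(x+r\vartheta).
\]
Therefore $(n-2)\int_{B_r(x)}e\leq r\int_{\partial B_r(x)}e$. This says that the derivative of the locally absolutely continuous function $\theta(x,\cdot)$ is non-negative.
\end{proof}

We set $\Theta(x)=\lim_{r\to0}\theta(x,r)$. As an infimum of continuous functions, $\Theta$ is upper semicontinuous.

The restriction $n\leq6$ enters only through the following known result.

\begin{theorem}[\cite{SU1,SU2,Ok}]\label{th_reg}
Let $3\leq n\leq6$. A map from an open subset of $\rr^n$ to $\sss^{n-1}$ which locally minimizes the Dirichlet energy is smooth outside a discrete set.
\end{theorem}

For $n=3$ this is the general regularity theorem of \cite{SU1}. For $n=4,5,6$ it follows by the dimension reduction of \cite{SU1} from the fact that minimizing tangent maps $\rr^j\to\sss^k$ with $j\leq k$ are constant. That fact is proved in \cite{SU2} for $k=3$ and in \cite{Ok} for $k=4,5$; see also \cite{LW}.

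\begin{lemma}\label{lem_tangent}
Let $x\in\rr^n$ and $r_j\to0$. A subsequence of the maps $v_j(y)=v(x+r_jy)$ converges strongly in $W^{1,2}_{loc}(\rr^n)$ to $\varphi(y/|y|)$, where $\varphi:\sss^{n-1}\to\sss^{n-1}$ is a smooth harmonic map. Moreover,
\begin{equation}\label{eq_density}
\Theta(x)=\frac{1}{n-2}\int_{\sss^{n-1}}|d\varphi|^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $|dv|^2\leq e\leq|dv|^2+t$, for $y\in\rr^n$ and $0<s<L/(2r_j)$ we have
\begin{equation}\label{eq_scale}
0\leq\theta(x+r_jy,r_js)-s^{2-n}\int_{B_s(y)}|dv_j|^2\leq t|B_1|r_j^2s^2.
\end{equation}
By Lemma \ref{lem_mono}, the sequence $v_j$ is bounded in $W^{1,2}_{loc}$. Along a subsequence it converges to a map $v_\infty$, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$, and the measures $|dv_j|^2dy$ converge weakly to a measure $\nu\geq|dv_\infty|^2dy$.

Let $R$ satisfy $\nu(\partial B_R)=0$, and let $w\in W^{1,2}_{loc}(\rr^n,\sss^{n-1})$ be equal to $v_\infty$ outside $B_R$. For $\delta>0$ put $A=B_{R+\delta}\setminus B_R$. Take a cut-off function $0\leq\eta\leq1$ supported in $B_{R+\delta}$ and equal to $1$ on $B_R$, and set $z_j=\eta w+(1-\eta)v_j$. Then $|z_j|\leq1$, with equality outside $A$, and
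\[
\limsup_j\int_A|dz_j|^2\leq C\nu(\overline A)
\]
with $C$ independent of $\delta$. Since $2<n$, Lemma \ref{lem_retr}(b) gives sphere valued maps $\Pi_{b_j}\circ z_j$ which agree with $z_j$ outside $A$ and satisfy the same bound. Use them in the rescaled form of \eqref{eq_locmin} on $B_{R+\delta}$, in which $t$ is replaced by $tr_j^2$. Letting $j\to\infty$ and then $\delta\to0$, we find
\[
\int_{B_R}|dv_\infty|^2\leq\nu(B_R)\leq\int_{B_R}|dw|^2.
\]
Thus $v_\infty$ locally minimizes the Dirichlet energy. The choice $w=v_\infty$ shows that the convergence is strong.

By \eqref{eq_scale}, $s^{2-n}\int_{B_s}|dv_\infty|^2=\Theta(x)$ for every $s>0$. The monotonicity formula for minimizers \cite{SU1} then shows that $v_\infty$ is homogeneous of degree zero. Its singular set is a cone, and it is discrete by Theorem \ref{th_reg}. So $v_\infty(y)=\varphi(y/|y|)$ with $\varphi$ smooth and harmonic, and \eqref{eq_density} follows.
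\end{proof}

We call any such $\varphi$ a tangent map of $v$ at $x$.

\subsection{A tangent map of non-zero degree}

\begin{proposition}\label{prop_point}
There is a point $x\in\rr^n$ with $\Theta(x)\geq\Theta_0$.
\end{proposition}

\begin{proof}
By \eqref{eq_density} and Lemma \ref{lem_degree}, it suffices to find a tangent map of non-zero degree. Suppose that all tangent maps of $v$ have degree zero. We shall construct a continuous twisted map without zeros.

Let $\bar v_r(x)$ be the mean value of $v$ on $B_r(x)$. It is continuous in $(x,r)$ and twisted in $x$. Since $|v|=1$, the Poincar\'e inequality gives
\[
1-|\bar v_r(x)|^2=\frac1{|B_r|}\int_{B_r(x)}|v-\bar v_r(x)|^2\leq C(n)\,\theta(x,r).
\]
Together with Lemma \ref{lem_mono}, this yields $\varepsilon=\varepsilon(n)>0$ such that
\begin{equation}\label{eq_nonzero}
\theta(x,r_0)<\varepsilon\quad\Longrightarrow\quad\bar v_r(x)\neq0\ \text{ for all }0<r\leq r_0.
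\end{equation}

Let $x$, $r_j$ and $\varphi$ be as in Lemma \ref{lem_tangent}, after passing to the subsequence, and let $v_\infty(y)=\varphi(y/|y|)$. Since $\varphi$ is smooth, there is $s\in(0,1/2)$ such that, for all $|y|=1$,
\[
s^{2-n}\int_{B_s(y)}|dv_\infty|^2<\frac\varepsilon2,\qquad
\Big|\frac1{|B_s|}\int_{B_s(y)}v_\infty-\varphi(y)\Big|<\frac12.
\]
By strong convergence and \eqref{eq_scale}, for all large $j$ and all $|y|=1$ we get
\begin{equation}\label{eq_goodsphere}
\theta(x+r_jy,sr_j)<\varepsilon,\qquad|\bar v_{sr_j}(x+r_jy)-\varphi(y)|<1.
\end{equation}
This has two consequences.

First, the closed periodic set $\Sigma=\{\Theta\geq\varepsilon\}$ is discrete. Indeed, if points $x_j\in\Sigma\setminus\{x\}$ converged to $x$, then \eqref{eq_goodsphere} with $r_j=|x_j-x|$ would give $\Theta(x_j)<\varepsilon$ for some $j$. Hence $\Sigma$ is finite modulo $L\zz^n$.

Second, for large $j$ and all $r\leq sr_j$, the restriction of $\bar v_r$ to $\partial B_{r_j}(x)$ is null-homotopic as a map into $\rr^n\setminus\{0\}$. To see this, use \eqref{eq_nonzero} to deform it to $\bar v_{sr_j}$ by increasing $r$. Then use the second inequality in \eqref{eq_goodsphere} to deform it linearly to $\varphi$, which has degree zero.

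Choose one such ball around each of the finitely many points of $\Sigma$ modulo $L\zz^n$. Take the radii so small that the closures of these balls and of their translates by $L\zz^n$ are pairwise disjoint. Let $K$ be the complement of all these open balls. It is compact modulo $L\zz^n$, and $\Theta<\varepsilon$ on $K$. The periodic open sets $\{\theta(\cdot,r)<\varepsilon\}$ increase as $r$ decreases, and they cover $K$. So $\bar v_r$ has no zero on $K$ when $r$ is small.

By the second consequence, for small $r$ the restriction $\bar v_r|_K$ extends continuously, without zeros, to each of the chosen balls. Extend it to their translates by the twisting rule. The resulting map contradicts Lemma \ref{lem_twist}(a).
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof (of Theorem \ref{th_It})]
Let $n\geq7$, and let $a$ be given by Proposition \ref{prop_high} with $r=r_t$. By \eqref{eq_It0},
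\[
I_t(u)\geq\int_{B_{r_t}(a)}(|du|^2-t)\geq\Theta_0r_t^{n-2}-t|B_{r_t}|=I_t(u_0).
\]

Let $3\leq n\leq6$, and let $x$ be given by Proposition \ref{prop_point}. Recall that $r_t<L/2$. By Lemma \ref{lem_mono}, $\theta(x,r_t)\geq\Theta_0$. The function $e-t$ is periodic and non-negative, so \eqref{eq_compare} gives
\[
I_t(u)\geq\int_Q(e-t)\geq\int_{B_{r_t}(x)}(e-t)\geq\Theta_0r_t^{n-2}-t|B_{r_t}|=I_t(u_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_convex})]
For $t\geq0$ define
\[
\mathcal D(t)=\int_\Omega(|du|^2-t)_+-\int_\Omega(|du_0|^2-t)_+.
\]
This function is continuous on $[0,\infty)$, because $\Omega$ has finite measure. For $t>0$ it equals $I_t(u)-I_t(u_0)$, since $du=du_0$ a.e. outside $\Omega$. By Theorem \ref{th_It} and continuity, $\mathcal D\geq0$ on $[0,\infty)$.

Let $\mu$ be the non-negative measure on $[0,\infty)$ such that $\mu([0,s])$ is the right derivative of $G$ at $s$. Then
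\[
G(s)=G(0)+\int_{[0,\infty)}(s-t)_+\,d\mu(t),
\]
and the required inequality follows from Tonelli's theorem.

Suppose that both sides are finite and equal. Then $\int\mathcal D\,d\mu=0$. If $G$ is strictly increasing, the point $0$ belongs to the support of $\mu$, and so $\mathcal D(0)=0$. Thus $u$ and $u_0$ have the same Dirichlet energy. Theorem \ref{th_p} with $p=2$ gives $u=u_0$.
\end{proof}

\begin{remark}
The concentration of the energy can be stated directly. If $u\in\cA_2(B)$ and $0<\rho<1$, there is a set $F\subset B$ with $|F|=|B_\rho|$ and
\[
\int_F|du|^2\geq\int_{B_\rho}|du_0|^2.
\]
Indeed, choose $t\geq0$ and $F$ of the given measure with $\{|du|^2>t\}\subset F\subset\{|du|^2\geq t\}$. Then $\int_F|du|^2=t|B_\rho|+\int_B(|du|^2-t)_+$, and the claim follows from $\mathcal D(t)\geq0$.
\end{remark}

\begin{remark}
Let $m>n$. Applying Theorems \ref{th_p} and \ref{th_convex} on the slices parallel to $\rr^n$, we see that both hold for the map $(x,z)\mapsto x/|x|$ from the unit ball of $\rr^n\times\rr^{m-n}$ to $\sss^{n-1}$. For the $p$-energy with integer $p$, the minimality of these maps is due to Coron and Gulliver \cite{CG}.
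\end{remark}

\end{document}
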